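\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Y}{\mathbf{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sub}{\operatorname{Sub}}

\title[Non-free boundaries and non-$C^*$-simple quotients]{Non-free boundary actions and non-$C^*$-simple quotients of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B05, 20F67 (Primary) 22D25, 20E06 (Secondary)}
\keywords{boundary action, topological freeness, acylindrically hyperbolic group, $C^*$-simplicity, property (T)}

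\begin{document}

\begin{abstract}
We prove that every countable acylindrically hyperbolic group with trivial finite radical has a faithful boundary action on the Cantor set that is not topologically free.
The action is $3$-filling, and this cannot be improved.
It follows that, for lattices in simple Lie groups, topological freeness of all faithful metrizable boundaries characterizes higher rank.

Moreover, we show that every such group has a quotient with the unique trace property that is not $C^*$-simple.
In particular, there are such examples with Kazhdan's property~(T).
\end{abstract}

\maketitle

\section{Introduction}

Boundary actions were introduced by Furstenberg for the study of Lie groups and their lattices, and their freeness properties now play a central role in the theory of group $C^*$-algebras.
Kalantar and Kennedy \cite{KK} proved that a discrete group is $C^*$-simple if and only if \emph{some} boundary action is topologically free.
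Breuillard, Kalantar, Kennedy, and Ozawa \cite{BKKO} proved that the unique trace property is equivalent to triviality of the amenable radical.
Le~Boudec \cite{Boudec} separated the two properties, using groups acting on trees in which half-trees have nontrivial amenable fixators.

It is natural to ask for which groups \emph{every} faithful boundary action is topologically free.
Thompson's group $V$ is $C^*$-simple and does not have this property \cite{LBMB}.
Lattices in center-free simple Lie groups of higher rank do have it, for metrizable boundaries, by the theorem of Boutonnet and Houdayer \cite{BH} that solved a problem of Glasner and Weiss \cite{GW}.

For lattices of rank one, and more generally for acylindrically hyperbolic groups with trivial finite radical, the known results point in the same direction.
These groups satisfy no mixed identity \cite{HO}.
Hence, by recent work of Rybak \cite{Rybak}, whenever such a group has an action of general type on a hyperbolic space that is faithful on the limit set, it is topologically free there.
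Their faithful extremely proximal minimal actions are also topologically free, see Proposition~\ref{prop:sharp}.
Ab\'ert and Elek \cite{AE} constructed faithful non-free minimal actions of free groups, but these preserve a measure and are not boundaries.
We refer to \cite{FLB} for related results on residually finite groups.

In this article, we show that the answer is nevertheless negative for \emph{all} countable acylindrically hyperbolic groups with trivial finite radical (Theorem~\ref{thm:main}).
No splitting is assumed, so the result applies for instance to lattices in $\mathrm{Sp}(n,1)$.
The boundary is the closure of a single conjugacy class of subgroups.
There are three fixed nontrivial elements such that each of these subgroups contains one of them, and yet the subgroups have trivial intersection.

The main tool is developed in Section~\ref{sec:subgroups}.
It is a non-normal version of the theorem of Dahmani, Guirardel, and Osin \cite{DGO} that the normal closure of a high power is free.
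The ping-pong argument is in the spirit of \cite{DGO,CMM}, and it relies on the exact projections of Bestvina, Bromberg, Fujiwara, and Sisto \cite{BBFS}.
The particular subgroup that we need is constructed in Section~\ref{sec:example}, and its orbit closure is studied in Section~\ref{sec:actions}.

In the final section, we ask whether property~(T) closes the gap between the unique trace property and $C^*$-simplicity.
Le~Boudec's groups act on trees without fixed points, so they do not decide this.
We show that each of our groups has a quotient with the unique trace property that is not $C^*$-simple, which gives a negative answer.
This part is short, and follows the idea behind the wreath-like products of Chifan, Ioana, Osin, and Sun \cite{CIOS}.
To our knowledge, neither of the two questions has been answered before, although we do not know a printed source that poses them in this form.

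\section{Preliminaries}

All groups are countable and discrete, and $[g,h]=ghg^{-1}h^{-1}$.

Let $G$ act on a compact Hausdorff space $X$.
The action is a \emph{boundary action} if it is minimal and the orbit closure of every probability measure on $X$ contains a point mass.
It is \emph{topologically free} if no nontrivial element fixes a nonempty open set pointwise.
Following \cite{JR}, it is \emph{$n$-filling} if for all nonempty open sets $U_1,\dotsc,U_n$ there are $g_1,\dotsc,g_n\in G$ with $g_1U_1\cup\dotsb\cup g_nU_n=X$.
We write $\Sub(G)\subseteq\{0,1\}^G$ for the compact space of subgroups of $G$, on which $G$ acts by conjugation.

From now on, $G$ is an acylindrically hyperbolic group \cite{Osin} with trivial finite radical, that is, without nontrivial finite normal subgroups.
By \cite[Corollary~1.7]{HO}, $G$ satisfies no \emph{mixed identity}: no nontrivial element of $G*F_n$ is killed by all the retractions $G*F_n\to G$.
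The only other consequence of the hypothesis that we use is the following combination of known results.
A left coset of a free subgroup with a given basis is viewed as a tree, in which $v$ is joined to $vs$ for each basis element $s$, and its metric is denoted by $d$.

\begin{proposition}\label{prop:proj}
There are a proper subgroup $D$ of $G$ that is free on five generators $a,b,c_1,c_2,c_3$, an integer $\theta\geq1$, and points $\pi_Y(Z)\in Y$ for all distinct $Y,Z\in\Y=G/D$, with the following properties, where $d_Y(W,Z)=d(\pi_Y(W),\pi_Y(Z))$.
\begin{itemize}
\item[(i)] $\pi_{gY}(gZ)=g\pi_Y(Z)$ for all $g\in G$.
\item[(ii)] If $W,Y,Z$ are distinct and $d_Y(W,Z)>\theta$, then $\pi_Z(W)=\pi_Z(Y)$.
\item[(iii)] For all $W,Z$, there are only finitely many $Y$ with $d_Y(W,Z)>\theta$.
\end{itemize}
\end{proposition}

\begin{proof}
By \cite[Theorem~2.24]{DGO}, $G$ has a hyperbolically embedded free subgroup of rank six.
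Let $D$ be a free factor of rank five in it; this is again hyperbolically embedded in $G$ by \cite[Proposition~4.35]{DGO}.
The cosets of a hyperbolically embedded subgroup carry equivariant set-valued projections satisfying the axioms of \cite{BBF}, see \cite[Section~3]{Bal}.
That is, the projections have uniformly bounded diameter, (iii) holds, and $d_Y(W,Z)>\theta$ implies $d_Z(W,Y)\leq\theta$.
Replacing the proper left-invariant metric on $D$ used there by the word metric only changes the constant.

By \cite[Theorem~4.1]{BBFS}, after increasing $\theta$, the projections can be modified equivariantly so that (ii) holds as an equality of nonempty finite sets.
Since $D$ is torsion-free, it acts freely on its nonempty finite subsets.
We can therefore choose a point in every such subset in an equivariant way, and this gives single-valued projections.
\end{proof}

We also project elements $x\in G$, by setting $\pi_Y(x)=x$ if $x\in Y$, and $\pi_Y(x)=\pi_Y(xD)$ otherwise.
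Then (i) and (iii) persist, and for distinct $Y,Z\in\Y$ and $x\in(G\cup\Y)\setminus\{Y,Z\}$ we have
\begin{equation}\label{eq:P}
d_Y(x,Z)>\theta\quad\Longrightarrow\quad\pi_Z(x)=\pi_Z(Y).
\end{equation}
Indeed, the conclusion holds by definition if $x\in Y$, and the hypothesis fails if $x\in Z$.

The point $e_Y=\pi_Y(1)$ is called the \emph{entry} of $Y$.
Note that $e_D=1$, and $e_Y=\pi_Y(D)$ for $Y\neq D$.

\section{Subgroups defined by projections}\label{sec:subgroups}

Write $[r]=\max(r-2\theta,0)$ for a real number $r$.
For $x,y\in G\cup\Y$, define
\[
\cP(x)=\{Y\in\Y\setminus\{x\}:d_Y(1,x)>2\theta\}
\quad\text{and}\quad
\Phi(x,y)=\sum_{W\in\Y\setminus\{x,y\}}[d_W(x,y)].
\]
Both are finite, $|\cP(x)|\leq\Phi(1,x)$, and $\cP(D)=\varnothing$.
The first two lemmas are variants of the properties of standard paths in \cite{BBFS}.

\begin{lemma}\label{lem:order}
Let $x\in G\cup\Y$ and $Y\in\Y\setminus\{x\}$ satisfy $d_Y(1,x)>\theta$.
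Then $\pi_W(x)=\pi_W(Y)$ for all $W\in\cP(Y)$, and
\begin{gather}
\cP(x)\setminus\{Y\}=\cP(Y)\cup\{W:d_W(Y,x)>2\theta\},\label{eq:split}\\
\Phi(1,x)=\Phi(1,Y)+[d_Y(1,x)]+\Phi(Y,x).\label{eq:add}
\end{gather}
Moreover, for every $x$, the set $\cP(x)$ is totally ordered by the relation $W<Y$ if $W\in\cP(Y)$.
For $W<Y$ in $\cP(x)$, we have $\pi_W(Y)=\pi_W(x)$ and $\pi_Y(W)=e_Y$.
\end{lemma}

\begin{proof}
Let $W\neq Y$.
If $d_W(1,Y)>\theta$, then $\pi_Y(W)=e_Y$ by \eqref{eq:P}.
Thus $W\neq x$ and $d_Y(x,W)>\theta$, so $\pi_W(x)=\pi_W(Y)$.
In the same way, $d_W(Y,x)>\theta$ implies $\pi_Y(W)=\pi_Y(x)$ and then $\pi_W(1)=\pi_W(Y)$.
If neither inequality holds, then $d_W(1,x)\leq2\theta$.
In all three cases
\[
[d_W(1,x)]=[d_W(1,Y)]+[d_W(Y,x)],
\]
which gives \eqref{eq:split} and \eqref{eq:add}.

The relation $<$ is irreflexive, and it is transitive by \eqref{eq:split}.
Suppose that $W,Y\in\cP(x)$ are distinct and $W\notin\cP(Y)$.
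Then $d_W(Y,x)>2\theta$ by \eqref{eq:split}, so $\pi_Y(W)=\pi_Y(x)$, and hence $Y\in\cP(W)$.
The last two equalities were obtained in the first paragraph.
\end{proof}

\begin{lemma}\label{lem:triangle}
If $x\in G$ and $d_Y(1,x)\leq\theta$, then $\Phi(1,x)\leq\Phi(1,Y)+\Phi(Y,x)+4\theta$.
\end{lemma}

\begin{proof}
Let $W_1<\dotsb<W_r$ be the elements of $\cP(x)$, none of which is $Y$.
For each $i$, we have $d_{W_i}(1,Y)>\theta$ or $d_{W_i}(Y,x)>\theta$.
Let $j$ be the largest index of the first kind, or $j=0$ if there is none.

If $i<j$, then $d_{W_j}(W_i,Y)=d_{W_j}(1,Y)>\theta$, so $\pi_{W_i}(Y)=\pi_{W_i}(W_j)=\pi_{W_i}(x)$.
If $i>j+1$, then $d_{W_{j+1}}(Y,W_i)=d_{W_{j+1}}(Y,x)>\theta$, so $\pi_{W_i}(Y)=\pi_{W_i}(W_{j+1})=\pi_{W_i}(1)$.
In both cases, the term of $W_i$ in $\Phi(1,x)$ also occurs on the right-hand side.
For the at most two remaining indices, use the triangle inequality and $[r+s]\leq[r]+[s]+2\theta$.
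\end{proof}

Fix an integer $L\geq6\theta$, and set $m=2L+1$ and $p_j=c_j^m$ for $j=1,2,3$.
Suppose that a point $t_Y\in Y$ has been chosen for every $Y\in\Y$.

A \emph{line} in $Y$ is a subset $v\langle c_j\rangle$ with $v\in Y$ and $j\in\{1,2,3\}$.
We call it \emph{open} if it contains an edge of the geodesic $[e_Y,t_Y]$, and \emph{closed} otherwise.
Let $F_Y$ be the subtree consisting of all $v\in Y$ such that $[e_Y,v]$ has at most $L$ edges in each closed line, and set
\[
A_Y=\langle vp_jv^{-1}:v\in F_Y\text{ and }v\langle c_j\rangle\text{ is closed}\rangle .
\]
The element $vp_jv^{-1}$ depends only on the line $v\langle c_j\rangle$, and $A_Y$ acts freely on $Y$ by left multiplication.
The set $F_Y$ contains $t_Y$ and the ball of radius $L$ around $e_Y$, and it is invariant under right multiplication by $\langle a,b\rangle$.

\begin{lemma}\label{lem:coset}
The group $A_Y$ is free on the given generators, one for each closed line meeting $F_Y$.
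Every $A_Y$-orbit in $Y$ meets $F_Y$ in exactly one point, and this point minimizes the distance to $e_Y$ in the orbit.
\end{lemma}

\begin{proof}
An open line that meets $F_Y$ is contained in it.
A closed line that meets $F_Y$ does so in a segment with $m$ vertices, centered at the point of the line nearest to $e_Y$.
Add one edge to each of these segments to turn it into a cycle.
The result is a Schreier graph of $D$ with spanning tree $F_Y$, and the added edges correspond to the given generators.
The graph is therefore $A_Y\backslash Y$, which gives the first two assertions.
Each added edge joins two vertices at the same distance from $e_Y$, so distances from $e_Y$ in the graph and in $F_Y$ agree.
This gives the last assertion.
\end{proof}

\begin{definition}
We say that $x\in G\cup\Y$ is \emph{reduced} if $\pi_Y(x)\in F_Y$ for all $Y\in\Y\setminus\{x\}$, and we set
\[
A=\langle A_Y:Y\in\Y\text{ is reduced}\rangle .
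\]
\end{definition}

The condition $\pi_Y(x)\in F_Y$ is automatic unless $Y\in\cP(x)$.
An element $x\in G$ is reduced precisely when the coset $Y=xD$ is reduced and $x\in F_Y$.
The coset $D$ is always reduced.

\begin{theorem}\label{thm:transversal}
For every choice of the points $t_Y$, the following hold.
\begin{itemize}
\item[(i)] $A$ is the free product of the groups $A_Y$ with $Y$ reduced.
\item[(ii)] Every coset $Ag$ contains exactly one reduced element.
\item[(iii)] Every conjugate of $A$ contains at least one of $p_1,p_2,p_3$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $x\in G$ be reduced, and let $h=h_1\dotsm h_n$, where $n\geq1$, $h_i\in A_{Y_i}\setminus\{1\}$, the $Y_i$ are reduced, and $Y_i\neq Y_{i+1}$.
We claim that $\pi_{Y_1}(hx)\notin F_{Y_1}$.
By Lemma~\ref{lem:coset}, it suffices to show that $y=h_2\dotsm h_nx$ satisfies $\pi_{Y_1}(y)\in F_{Y_1}$.
This is clear for $n=1$.
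For $n>1$, we have $\pi_{Y_2}(y)\notin F_{Y_2}$ by induction, while $\pi_{Y_2}(Y_1)\in F_{Y_2}$.

If $d_{Y_2}(y,Y_1)>\theta$, then $\pi_{Y_1}(y)=\pi_{Y_1}(Y_2)\in F_{Y_1}$.
Otherwise $d_{Y_2}(1,Y_1)>L-\theta>\theta$, so $\pi_{Y_1}(Y_2)=e_{Y_1}$.
Also $d_{Y_1}(y,Y_2)\leq\theta$, since otherwise \eqref{eq:P} would give $\pi_{Y_2}(y)=\pi_{Y_2}(Y_1)$.
Thus $\pi_{Y_1}(y)$ is within $\theta$ of $e_{Y_1}$, and again lies in $F_{Y_1}$.
The claim shows that $hx$ is not reduced, which proves (i) and the uniqueness in (ii).

Suppose next that $Ag$ has no reduced element.
For $x\in Ag$, let $Y(x)$ be the first $Y\in\cP(x)$ with $\pi_Y(x)\notin F_Y$.
It is reduced by Lemma~\ref{lem:order}.
Among the $x\in Ag$ with $\Phi(1,x)$ minimal, choose one with $|\cP(Y(x))|$ maximal.
This is possible because $|\cP(Y(x))|\leq\Phi(1,x)$.

Put $Y=Y(x)$, choose $h\in A_Y$ with $h\pi_Y(x)\in F_Y$, and set $x'=hx$.
Then $\Phi(Y,x')=\Phi(Y,x)$ and $d_Y(1,x')\leq d_Y(1,x)$, and moreover $[d_Y(1,x)]>L-2\theta\geq4\theta$.
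If $d_Y(1,x')\leq\theta$, then Lemma~\ref{lem:triangle} and \eqref{eq:add} give $\Phi(1,x')<\Phi(1,x)$, which is impossible.
So \eqref{eq:add} applies to $x'$ as well, and minimality forces $d_Y(1,x')=d_Y(1,x)$ and $\Phi(1,x')=\Phi(1,x)$.
Now $Y\in\cP(x')$, and $\pi_W(x')\in F_W$ for $W=Y$ and for all $W<Y$.
Hence $Y(x')>Y$, contradicting the choice of $x$.

Finally, $g^{-1}Ag=x^{-1}Ax$ for the reduced element $x\in Ag$.
A geodesic has at most two edges at $x$, so some line $x\langle c_j\rangle$ is closed, and $xp_jx^{-1}\in A$.
\end{proof}

\begin{remark}\label{rem:normal}
If $t_Y=e_Y$ for all $Y$, then all lines are closed.
The last paragraph of the proof then shows that $A$ is the normal closure of $\{p_1,p_2,p_3\}$, and we recover a case of \cite[Theorem~2.27]{DGO}.
A given $g\neq1$ is reduced when $L$ is large, and then $g\notin A$.
\end{remark}

\section{An example}\label{sec:example}

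We now choose the points $t_Y$.
The aim is to open enough lines to make the normal core of $A$ trivial, by a rule that is local enough to give a boundary.

\begin{lemma}\label{lem:conjugate}
Every $g\in G\setminus\{1\}$ has a conjugate $g'$ with $\pi_D(g')=1$.
\end{lemma}

\begin{proof}
Pick $s\in G\setminus D$.
After multiplying on the left by an element of $D$, we may assume that $\pi_D(s)=1$.
Put $q=\pi_D(s^{-1})$, and $g'=szgz^{-1}s^{-1}$ for $z\in D$.
By \eqref{eq:P}, it suffices to choose $z$ so that
\[
d_{sD}(D,g')=d\big(q,\,z\pi_D(gz^{-1}s^{-1})\big)
\]
exceeds $\theta$.
If $g\in D$, this distance is $d(q,zgz^{-1}q)$, which is unbounded in $z$.
If $g\notin D$, then for all long $z$ we have
\[
d_{gD}(D,gz^{-1}s^{-1})=d(\pi_D(g^{-1}D),z^{-1}q)>\theta .
\]
Thus $\pi_D(gz^{-1}s^{-1})=\pi_D(gD)$ does not depend on $z$, and the distance is again unbounded.
\end{proof}

Fix a sequence $g_1,g_2,\dotsc$ of nontrivial elements with $\pi_D(g_k)=1$ that meets every nontrivial conjugacy class.

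The \emph{root} of a coset $Y\neq D$ is its entry $e_Y$, and the root of $D$ is the end $b^{-\infty}$ of the tree $D$.
For $k\geq1$, a vertex $v\in Y$ is \emph{$k$-marked} if the label of the geodesic from $v$ to the root of $Y$ begins with $a^{-k}b^{-1}$.
The \emph{parent} of a coset $Z\neq D$ is the last element of $\cP(Z)$, or $D$ if $\cP(Z)$ is empty.

We define a \emph{target} $T(Z)\in G\cup\{*\}$ by induction on $|\cP(Z)|$, starting with $T(D)=*$.
If $Z\neq D$ has parent $Y$ and $v=\pi_Y(Z)$, then
\[
T(Z)=
\begin{cases}
T(Y)&\text{if $T(Y)\neq*$ and $\pi_Y(T(Y))=v$},\\
vg_k&\text{if the first case does not apply and $v$ is $k$-marked},\\
*&\text{otherwise}.
\end{cases}
\]
Finally, put $t_Z=\pi_Z(T(Z))$ if $T(Z)\neq*$, and $t_Z=e_Z$ if $T(Z)=*$.
In this section and in Theorem~\ref{thm:main}, $A$ is the subgroup associated with this choice.

\begin{lemma}\label{lem:core}
We have $\bigcap_{g\in G}g^{-1}Ag=\{1\}$.
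\end{lemma}

\begin{proof}
The vertex $a^k\in D$ is reduced and $k$-marked.
Put $x=a^kg_k$, so that $\pi_D(x)=a^k\in F_D$, and let $W_1<\dotsb<W_r$ be the elements of $\cP(x)\setminus\{D\}$.
The parent of $W_1$ is $D$.
Since $d_{W_1}(x,D)>\theta$, we have $\pi_D(W_1)=a^k$, and hence $T(W_1)=x$.
By Lemma~\ref{lem:order}, the parent of $W_{i+1}$ is $W_i$, and $\pi_{W_i}(W_{i+1})=\pi_{W_i}(x)$.
It follows that $T(W_i)=x$ for all $i$, so $\pi_{W_i}(x)=t_{W_i}\in F_{W_i}$.

Thus $a^k$ and $a^kg_k$ are distinct reduced elements, and $a^kg_ka^{-k}\notin A$ by Theorem~\ref{thm:transversal}.
Therefore $A$ contains no nontrivial conjugacy class.
\end{proof}

For $y\in G$ and $n\geq1$, remove the edge between $yb^{-n}$ and $yb^{-n+1}$ from the tree $Y=yD$, and let $B_n(y)$ be the half-tree that contains $y$.
We say that $y$ is \emph{$n$-deep} if it is reduced and none of $e_Y$, $t_Y$, and the root of $Y$ lies in $B_n(y)$ or is an end of it.

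\begin{lemma}\label{lem:convergence}
If $y_n$ is $n$-deep for every $n$, then $y_n^{-1}Ay_n\to A$ in $\Sub(G)$.
\end{lemma}

\begin{proof}
Write $Y_n=y_nD$ and $B_n=B_n(y_n)$.
Each assertion below concerns a fixed element or coset, and holds for all sufficiently large $n$.

Let $x\in(G\cup\Y)\setminus\{D\}$.
The point $\pi_{Y_n}(y_nx)=y_n\pi_D(x)$ lies in $B_n$, and its distance from $e_{Y_n}$ tends to infinity.
So \eqref{eq:split} gives
\begin{equation}\label{eq:translate}
\cP(y_nx)=\cP(Y_n)\cup\{Y_n\}\cup y_n\big(\cP(x)\setminus\{D\}\big).
\end{equation}

\emph{Step 1.} For every coset $Z\neq D$, we have $e_{y_nZ}=y_ne_Z$ and $T(y_nZ)=y_nT(Z)$, where $y_n*=*$.

First, $y_nZ\neq D$ by \eqref{eq:translate}, and $e_{y_nZ}=\pi_{y_nZ}(Y_n)=y_ne_Z$ by \eqref{eq:P}.
Let $Y$ be the parent of $Z$.
By \eqref{eq:translate}, the parent of $y_nZ$ is $y_nY$.
If $Y\neq D$, then by induction $y_n$ carries the root and the target of $Y$ to those of $y_nY$, and the assertion follows from the definition of $T$.

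Suppose that $Y=D$, and put $v=\pi_D(Z)$.
The first case in the definition of $T$ does not apply to $Z$, because $T(D)=*$.
It does not apply to $y_nZ$ either, because $y_nv\in B_n$ and $t_{Y_n}\notin B_n$.
The geodesic from $v$ to the root of $D$ and the geodesic from $y_nv$ to the root of $Y_n$ both begin with the label of $[v,b^{-n}]$, and this label ends with $b^{-1}$.
Hence $v$ is $k$-marked if and only if $y_nv$ is $k$-marked, which completes Step~1.

In particular, for $Z\neq D$, the element $y_n$ carries the closed lines of $Z$ to those of $y_nZ$, and $F_{y_nZ}=y_nF_Z$.

\emph{Step 2.} If $x\in G$ is reduced, then so is $y_nx$.

We check the cosets $W$ in \eqref{eq:translate}.
If $W\in\cP(Y_n)$, then $\pi_W(y_nx)=\pi_W(Y_n)\in F_W$, since $Y_n$ is reduced.
The cosets in $y_n(\cP(x)\setminus\{D\})$ are covered by Step~1.
For $W=Y_n$, put $u=\pi_D(x)\in F_D$.
The geodesic $[e_{Y_n},y_nu]$ consists of an initial segment of $[e_{Y_n},y_n]$, then a nonempty sequence of $b$-edges, and then a terminal segment of $y_n[1,u]$.
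We have $y_n\in F_{Y_n}$, and $[1,u]$ has at most $L$ edges in any line, since all lines of $D$ are closed.
Hence $y_nu\in F_{Y_n}$.

\emph{Step 3.} The group $A$ is generated by the elements $xp_jx^{-1}$, where $x$ is reduced and $x\langle c_j\rangle$ is closed.
For such a pair, $y_nx$ is reduced by Step~2, and the line $y_nx\langle c_j\rangle$ is closed.
The latter follows from Step~1 if $x\notin D$.
If $x\in D$, it holds because the line lies in $B_n$, which is disjoint from $[e_{Y_n},t_{Y_n}]$.
Thus every $h\in A$ belongs to $y_n^{-1}Ay_n$ for large $n$.

If $g\notin A$, write $g=hx$ with $h\in A$ and $x\neq1$ reduced.
Then $y_n$ and $y_nx$ are distinct reduced elements, so $x\notin y_n^{-1}Ay_n$ by Theorem~\ref{thm:transversal}.
Hence $g\notin y_n^{-1}Ay_n$ for large $n$.
\end{proof}

\begin{proposition}\label{prop:contract}
For every neighborhood $U$ of $A$ in $\Sub(G)$, there are elements $s_i\in G$, $i\in\Z$, such that each conjugate $H$ of $A$ satisfies $s_iHs_i^{-1}\in U$ for all but at most two $i$.
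\end{proposition}

\begin{proof}
By Lemma~\ref{lem:convergence}, there is $n$ such that $y^{-1}Ay\in U$ for every $n$-deep $y$.
Set $s_i=(a^ib^n)^{-1}$, and write $H=x^{-1}Ax$ with $x$ reduced.
The elements $xa^ib^n$ are reduced, and the half-trees $B_n(xa^ib^n)$ of $Y=xD$ are pairwise disjoint.
At most two of $e_Y$, $t_Y$, and the root of $Y$ are distinct: the root is $e_Y$ when $Y\neq D$, and $t_D=e_D$.
Hence $xa^ib^n$ is $n$-deep for all but at most two $i$.
\end{proof}

\section{Boundary actions of acylindrically hyperbolic groups}\label{sec:actions}

\begin{theorem}\label{thm:main}
Let $G$ be a countable acylindrically hyperbolic group with trivial finite radical.
Then $G$ has a faithful $3$-filling boundary action on a Cantor set $X\subseteq\Sub(G)$ that is not topologically free.
In fact, there are three nontrivial elements of $G$ such that every point of $X$ has a neighborhood fixed pointwise by one of them.
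\end{theorem}

\begin{proof}
Let $X$ be the closure of the conjugacy class of $A$.
If $U$ is clopen, then the conclusion of Proposition~\ref{prop:contract} is a closed condition on $H$, so it holds for every $H\in X$.
In particular, $A$ lies in the orbit closure of every $H\in X$, and the action is minimal.

Let $\mu$ be a probability measure on $X$, and let $U$ be a clopen neighborhood of $A$.
Then $\sum_{i=1}^N(s_i\mu)(U)\geq N-2$ for all $N$, so some translate of $\mu$ gives $U$ mass at least $1-2/N$.
Hence $\delta_A$ lies in the orbit closure of $\mu$, and $X$ is a boundary.

Given nonempty open sets $U_1,U_2,U_3$ in $X$, choose $h_j\in G$ and a clopen neighborhood $U$ of $A$ in $X$ with $h_jU\subseteq U_j$ for all $j$.
The sets $s_j^{-1}U$, $j=1,2,3$, cover $X$, so the sets $s_j^{-1}h_j^{-1}U_j$ do as well.
Thus the action is $3$-filling.

By Theorem~\ref{thm:transversal}~(iii), the clopen sets $\{H\in X:p_j\in H\}$, $j=1,2,3$, cover $X$.
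The $j$th set is fixed pointwise by $p_j$.

It remains to show that the kernel $M$ of the action is trivial.
Take $f_1,f_2,f_3\in M$, and put $u_j=[f_j,p_j]\in M$.
Let $H\in X$, and choose $j$ with $p_j\in H$.
Since $M$ normalizes $H$, the element $u_j$ belongs to $H\cap M$, and this is a normal subgroup of $M$.
Hence $[[u_1,u_2],u_3]\in H$.
As $H$ was arbitrary, Lemma~\ref{lem:core} gives $[[u_1,u_2],u_3]=1$.

If $f\in M$ is nontrivial, this says that $G$ satisfies the equation
\[
\big[\big[[z_1fz_1^{-1},p_1],[z_2fz_2^{-1},p_2]\big],[z_3fz_3^{-1},p_3]\big]=1
\]
for all $z_1,z_2,z_3$.
The left-hand side is a nontrivial element of $G*F(z_1,z_2,z_3)$.
Indeed, the subgroup generated by $G$ and the $z_jGz_j^{-1}$ is their free product, and the three inner commutators are nontrivial elements of distinct free factors of the kernel of its retraction onto $G$.
This is a mixed identity, a contradiction.

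Finally, $X$ is infinite since the action is faithful.
By minimality it has no isolated points, so it is a Cantor set.
\end{proof}

The number $3$ is optimal.
The $2$-filling actions are the minimal extremely proximal ones, and for these we include the standard double commutator argument, cf.~\cite{LBMB}.

\begin{proposition}\label{prop:sharp}
Every faithful $2$-filling action of $G$ on a compact Hausdorff space is topologically free.
\end{proposition}

\begin{proof}
The space is infinite and the action is minimal, so there are no isolated points.
Every proper closed set can be moved into any nonempty open set.
Let $G_V$ denote the group of elements that fix the complement of $V$ pointwise.
If the action is not topologically free, then $G_V$ is nontrivial for every nonempty open $V$.
It is also nonabelian, since a nontrivial element of $G_V$ moves some smaller open set off itself.

Fix a nonempty open set $V_0$ that is not dense, and let $N$ be a nontrivial normal subgroup.
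Choose $h\in N$ and a nonempty open set $V$ with $hV\cap V=\varnothing$.
Then $[u,w]=[[u,h],w]\in N$ for all $u,w\in G_V$.
Since $V_0$ can be moved into $V$, we get that $N$ contains the nontrivial group $[G_{V_0},G_{V_0}]$.
This holds for every $N$, contradicting Remark~\ref{rem:normal}.
\end{proof}

\begin{corollary}
Let $\Lambda$ be a lattice in a connected noncompact simple Lie group with trivial center.
Then all faithful boundary actions of $\Lambda$ on metrizable spaces are topologically free if and only if the real rank is at least two.
\end{corollary}

\begin{proof}
In higher rank, every minimal action of $\Lambda$ on an infinite compact metrizable space is topologically free \cite[Corollary~F]{BH}.
In rank one, $\Lambda$ is non-elementary relatively hyperbolic, and thus acylindrically hyperbolic.
Its finite radical is trivial by the Borel density theorem, so Theorem~\ref{thm:main} applies.
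\end{proof}

\section{Quotients and property (T)}

Recall that a group is \emph{$C^*$-simple} if its reduced $C^*$-algebra is simple, and has the \emph{unique trace property} if this algebra has only one tracial state.
The latter holds precisely when the amenable radical is trivial \cite[Theorem~1.3]{BKKO}, and the former passes to normal subgroups \cite[Theorem~1.4]{BKKO}.
By the work of Le~Boudec \cite{Boudec,Boudec2}, there is a finitely generated nonamenable simple group $\Gamma$ that is not $C^*$-simple.

\begin{theorem}\label{thm:quotient}
Every countable acylindrically hyperbolic group $G$ with trivial finite radical has a quotient that has the unique trace property but is not $C^*$-simple.
\end{theorem}

\begin{proof}
Let $N$ be the normal closure of $\{p_1,p_2,p_3\}$.
By Remark~\ref{rem:normal}, Theorem~\ref{thm:transversal}, and Lemma~\ref{lem:coset}, $N$ is free on an infinite set $\mathcal B$ of conjugates of the $p_j$.
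Moreover, every $G$-conjugate of an element of $\mathcal B$ is $N$-conjugate to an element of $\mathcal B$.

If $h\notin D$ commuted with $p_j$, then $p_j$ would fix $hD$ and hence the vertex $\pi_D(hD)$, which is impossible.
So the centralizer of $p_j$ in $G$ is $\langle c_j\rangle$, and it has finite image in $G/N$.
Consequently, for $\beta,\beta'\in\mathcal B$, the elements $g\in G$ for which $g\beta g^{-1}$ is $N$-conjugate to $\beta'$ lie in finitely many cosets of $N$.

Choose a surjection $\phi\colon N\to\Gamma$ that is trivial on all but finitely many elements of $\mathcal B$.
Let $R$ be a transversal for $N$ in $G$, and define
\[
\psi\colon N\to\prod_{r\in R}\Gamma,\qquad\psi(h)=\big(\phi(rhr^{-1})\big)_{r\in R}.
\]
The kernel of $\psi$ is the normal core of $\ker\phi$ in $G$, so $S=\psi(N)$ is a normal subgroup of the quotient $G_1=G/\ker\psi$.
By the previous paragraph, every element of $S$ has finite support.

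Let $I\subseteq R$ be minimal among the supports of nontrivial elements of $S$, and let $S_I$ be the normal subgroup of $S$ consisting of the elements supported in $I$.
Any coordinate in $I$ maps $S$ onto $\Gamma$, and it maps $S_I$ injectively onto a nontrivial normal subgroup of $\Gamma$.
Hence $S_I\cong\Gamma$.

Let $Q$ be the quotient of $G_1$ by its amenable radical.
Then $Q$ has trivial amenable radical, and so it has the unique trace property.
Since $\Gamma$ is simple and nonamenable, $S_I$ embeds in $Q$ as a subnormal subgroup.
Therefore $Q$ is not $C^*$-simple.
\end{proof}

\begin{corollary}\label{cor:T}
There is an infinite group with property~\textup{(T)} that has the unique trace property but is not $C^*$-simple.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:quotient} to a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$.
Property~(T) passes to quotients, and the quotient is infinite since it contains $\Gamma$.
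\end{proof}

\begin{remark}
The group in Corollary~\ref{cor:T} is not simple, and it is not residually finite, because it contains $\Gamma$.
We do not know whether there is an infinite simple Kazhdan group that is not $C^*$-simple, or a residually finite group with the unique trace property that is not $C^*$-simple.
Theorem~\ref{thm:main} shows that residual finiteness alone does not make a faithful boundary action topologically free.
The stabilizers in our construction are nonamenable, so it does not decide the second question.
\end{remark}

\end{document}
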